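\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\ii}{{\tt i}}
\newcommand{\Gam}{\hat\Gamma_X}

\begin{document}
\title{A purity theorem for Stokes data of quantum connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that integrality of Stokes data in an isomonodromic family can fail only along divisors of the parameter space. As an application, let $X$ be a Fano manifold whose cohomology is generated by divisors and whose small quantum cohomology ring is normal. We show that the Stokes matrices of $X$ are integral, without using a mirror or solving the quantum differential equation. If $X$ also satisfies Gamma conjecture I and $K^0(X)$ is generated by line bundles, then the asymptotic classes form a basis of the Gamma lattice. This is the $K$-theoretic part of Gamma conjecture II.
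\end{abstract}
\maketitle

\section{Introduction}
Dubrovin's conjecture and its variants predict that certain transcendentally defined numbers are integers. This paper gives a mechanism which produces that integrality. We recall the conjectures in \S\ref{i1} and earlier work in \S\ref{i2}. The results and their limits are described in \S\ref{i3}--\S\ref{i5}.

\subsection{Dubrovin type conjectures}\label{i1}
Let $X$ be a Fano manifold and $\tau\in H^2(X)$. The quantum connection
\[
\nabla=d-\Big(\frac1z\,(c_1(X)*_\tau)-\mu\Big)\frac{dz}{z}
\]
is irregular at $z=0$. Here $\mu$ is the grading operator. When the eigenvalues $u_1,\dots,u_N$ of $c_1(X)*_\tau$ are distinct, the flat sections of growth $e^{-u_i/z}$ on a wide sector determine classes $A_1,\dots,A_N\in H^\bullet(X)$, called asymptotic classes. Their Gram matrix for a natural pairing $[\cdot,\cdot)_X$ is the Stokes matrix.

Dubrovin \cite{dub98} conjectured that this matrix is the Euler matrix of a full exceptional collection $E_1,\dots,E_N$ of $D^b(X)$. Gamma conjecture II of Galkin, Golyshev and Iritani \cite{ggi} asks that $A_i=\Gam\Ch(E_i)$, where $\Gam$ is the Gamma class and $\Ch=\sum_p(2\pi\ii)^p\mathrm{ch}_p$. Sanda and Shamoto \cite{ss} extended the prediction beyond the semisimple case, using semiorthogonal decompositions, and proved it for complete intersections of index at least two.

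Behind these statements lies an arithmetic one: the Stokes structure should be defined over the lattice $\Gam\Ch K^0(X)$ of \cite{iri09}, \cite{kkp}, where $K^0$ is topological $K$-theory. This is the statement studied here.

\subsection{Earlier work}\label{i2}
Gamma conjecture II is known for Grassmannians \cite{ggi}, toric Fano manifolds \cite{fz}, quadrics \cite{hk}, del Pezzo surfaces \cite{hklsu} and Milnor hypersurfaces \cite{hklso}. These proofs identify the asymptotic classes, by a mirror, by explicit solutions, or by following eigenvalues along chosen paths. The closest in aim to this paper is \cite{hklsu}, where Gamma conjecture II is deduced from Gamma conjecture I once suitable paths and mutations have been exhibited.

The formal structure at $z=0$ is understood much more generally, by Pomerleano--Seidel \cite{ps} and Chen \cite{chen}. Their theorems do not address the Stokes matrices.

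\subsection{Local blocks}\label{i3}
Let $\Lambda$ be the semigroup algebra of the lattice points in the Mori cone of $X$, and put
\[
QH(X):=(H^\bullet(X)\otimes\Lambda,*),\qquad B_X:=\operatorname{Spec}\Lambda .
\]
The variety $B_X$ is toric, with open orbit $H^2(X)/2\pi\ii H^2(X;\Z)$. We say that $X$ has \emph{simple spectrum} if $c_1(X)*_\tau$ has distinct eigenvalues for general $\tau$.

As $\tau$ approaches a point $b\in B_X$, the eigenvalues gather into clusters. Each cluster gives a principal submatrix of the Stokes matrix, which we call a \emph{local block} at $b$ (Definition \ref{block}). At the torus fixed point all eigenvalues vanish, and the local block is the whole Stokes matrix. At a general point of a divisor the blocks are typically much smaller.

\subsection{The main theorems}\label{i4}
\begin{theorem}\label{main1}
Let $X$ be a Fano manifold with simple spectrum and let $R\subset\C$ be a subring. If the local blocks at a very general point of every divisor of $B_X$ have entries in $R$, then all Stokes matrices of $X$ have entries in $R$.
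\end{theorem}

This is a special case of Theorem \ref{purity}, which concerns arbitrary families of Stokes filtered local systems and assumes no semisimplicity. Its hypothesis can be checked on the ring $QH(X)$ alone in the following situation.

\begin{theorem}\label{main2}
Let $X$ be a Fano manifold such that $H^\bullet(X)$ is generated by $H^2(X)$ and $QH(X)$ is a normal ring.
\begin{enumerate}
\item $X$ has simple spectrum, and all its Stokes matrices are integral. The lattice $V_\Z$ spanned by the asymptotic classes is independent of all choices. It is stable under $\Ch(\ell)\cup$ for every line bundle $\ell$.
\item Suppose that $\Gam$ is proportional to an asymptotic class for some $\tau$ and some sector. This holds if $X$ satisfies Gamma conjecture I. Then $V_\Z\otimes\mathbb Q=\Gam\Ch K^0(X)\otimes\mathbb Q$. If moreover line bundles generate $K^0(X)$ modulo torsion, then $V_\Z=\Gam\Ch K^0(X)$.
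\end{enumerate}
\end{theorem}

We also prove the analogue of (1) for Frobenius manifolds with normal spectral cover (Theorem \ref{frob}). In \S\ref{ex} we apply Theorem \ref{main2} to the varieties parametrizing a point of $\PP^n$ together with $k$ hyperplanes through it.

These results fall short of the conjectures of \S\ref{i1} in two ways. They produce classes in $K$-theory, but no exceptional objects or semiorthogonal decompositions. Also, Theorem \ref{main1} is empty in Picard rank one, where the fixed point is itself a divisor.

\subsection{The method}\label{i5}
Consider the shortest difference $u_i-u_j$ whose Stokes coefficient is not in $R$. Wall-crossing changes that coefficient only by products of coefficients of shorter differences, so it stays outside $R$. It follows that the reciprocal of its length is plurisubharmonic, and such a function cannot become unbounded only in codimension two.

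The wall-crossing formula is that of Cecotti--Vafa \cite{cv} and Dubrovin \cite{dub99}. The idea that wall-crossing data are determined at the loci where masses vanish comes from attractor flows \cite{den}, \cite{ks}. Theorem \ref{purity} is a counterpart, for subgroups, of the extension of holonomic microdifferential submodules across codimension two in Kashiwara--Vilonen \cite{kv}. None of \cite{den}, \cite{ks}, \cite{kv} is used in the proof.

\subsection{Plan of the paper}
In \S2 we fix notation for Stokes factors. In \S3 we prove the purity theorem. In \S4 we apply it to quantum connections and prove Theorem \ref{main1}. In \S5 we compute local blocks along divisors and prove Theorem \ref{main2}. Examples are given in \S6.

\section{Preliminary}
\subsection{Families of Stokes filtrations}
For $\theta\in S^1=\R/2\pi\Z$ and $c,c'\in\C$, write $c'\leqslant_\theta c$ if $c'=c$ or $\Re(e^{-\ii\theta}c')<\Re(e^{-\ii\theta}c)$.

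Let $U$ be a complex manifold. Let $C\subset U\times\C$ be a closed complex submanifold which is a finite covering of $U$. The points of a fibre $C_y\subset\C$ are called exponents. Locally on $U$ we regard them as holomorphic functions.

\begin{definition}
A family of Stokes filtered local systems with exponents $C$ is a local system $\LL$ on $U\times S^1$, with subsheaves $\LL_{\leqslant c}$ indexed by the local sheets of $C$, satisfying the following condition. Near every point there is a decomposition $\LL=\bigoplus_c\LL_c$ into local systems such that the stalk of $\LL_{\leqslant c}$ at $(y,\theta)$ is $\bigoplus_{c'(y)\leqslant_\theta c(y)}\LL_{c'}$.
\end{definition}

The graded quotients $\gr_c\LL$ form a local system $\gr\LL$ on $C\times S^1$.

\subsection{Stokes factors}\label{factors}
We call $\theta$ \emph{generic} at $y$ if no difference of distinct exponents at $y$ lies in $e^{\ii\theta}\R$. For such $\theta$ there is a unique splitting
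\[
f_{y,\theta}:\bigoplus_c\gr_c\LL\xrightarrow{\sim}\LL
\]
of the filtration over the arc $[\theta-\pi/2,\theta+\pi/2]$; see \cite[Proposition 2.2]{hs}. A splitting over this compact arc extends to a neighborhood in $U\times S^1$. By uniqueness, $f_{y,\theta}$ is therefore locally constant on the set of generic pairs $(y,\theta)$.

For any $\theta$, the Stokes factor is
\[
K_{y,\theta}:=f_{y,\theta-\delta}^{-1}\circ f_{y,\theta+\delta}\qquad(0<\delta\ll1).
\]
Its diagonal components are identities. For $c\ne c'$, its component from $\gr_c\LL$ to $\gr_{c'}\LL$ vanishes unless $c-c'\in e^{\ii\theta}\R_{>0}$ (\cite{bjr}, \cite[\S2.4]{ss}).

\begin{definition}
Let $c\neq c'$ be exponents at $y$, and put $\theta=\arg(c-c')$. The Stokes coefficient
\[
s_y(c,c'):(\gr_c\LL)_{y,\theta}\to(\gr_{c'}\LL)_{y,\theta}
\]
is the corresponding component of $K_{y,\theta}$. We call $\theta$ the direction and $|c-c'|$ the length of the pair $(c,c')$.
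\end{definition}

\section{The purity theorem}
Fix a family $\LL$ as above and a locally constant subsheaf of abelian groups $G\subset\gr\LL$.

\subsection{The shortest defective pair}
\begin{definition}
A pair $(c,c')$ is defective at $y$ if $s_y(c,c')(G_c)\not\subset G_{c'}$. We put
\[
h(y):=\max\big\{\,|c-c'|^{-1}\ \big|\ (c,c')\text{ is defective at }y\,\big\},
\]
with $h(y)=0$ if there is no defective pair.
\end{definition}

The set of defective pairs is not locally constant in general. The function $h$, however, does not jump.

\begin{lemma}\label{psh}
The function $h$ is continuous and plurisubharmonic on $U$.
\end{lemma}
\begin{proof}
Fix $y_0\in U$ and a direction $\theta_0$ of some pair at $y_0$. Choose $\delta>0$ so that $[\theta_0-\delta,\theta_0+\delta]$ contains no other such direction. For $y$ near $y_0$, the pairs whose direction at $y$ lies in this interval are exactly those with direction $\theta_0$ at $y_0$.

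The splittings at $\theta_0\pm\delta$ do not depend on $y$ near $y_0$. Hence $K_{y_0,\theta_0}$ is the ordered product of the factors $K_{y,\theta}$ with $|\theta-\theta_0|<\delta$. Taking components, we obtain
\begin{equation}\label{wc}
s_{y_0}(c,c')=s_y(c,c')+\sum s_y(c_{k-1},c_k)\circ\cdots\circ s_y(c_0,c_1).
\end{equation}
The sum runs over certain chains $c=c_0,\dots,c_k=c'$ with $k\geq2$, all of whose steps have direction $\theta_0$ at $y_0$. At $y_0$ the lengths of the steps add up to the length of $(c,c')$, so every step is strictly shorter than $(c,c')$.

We solve \eqref{wc} by induction on the length at $y_0$. It shows that $s_y(c,c')-s_{y_0}(c,c')$ is an integral linear combination of compositions of coefficients $s_{y_0}$ of strictly shorter pairs.

If $h(y_0)=0$, it follows that $h=0$ near $y_0$. Otherwise put $l=1/h(y_0)$, and let $P$ be the set of defective pairs of length $l$ at $y_0$. For $y$ near $y_0$ we have:
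\begin{itemize}
\item a pair of length less than $l$ at $y_0$ is not defective at $y$;
\item a pair of length $l$ at $y_0$ is defective at $y$ if and only if it lies in $P$;
\item a pair of length greater than $l$ at $y_0$ is longer at $y$ than every pair in $P$.
\end{itemize}
Therefore
\[
h(y)=\max_{(c,c')\in P}|c(y)-c'(y)|^{-1}
\]
near $y_0$. This is a finite maximum of absolute values of holomorphic functions.
\end{proof}

\subsection{Extension across codimension two}
Now let $U=B\setminus\Sigma$, where $B$ is a connected normal complex space and $\Sigma$ is a proper closed analytic subset containing the singular locus. Assume that the exponents are locally bounded on $B$. They are then the roots of a monic polynomial with holomorphic coefficients on $B$. Near a point $b\in B$ they fall into \emph{clusters}, one for each distinct root at $b$.

\begin{definition}
We say that $G$ is compatible at $b$ if, for all $y\in U$ near $b$, no pair of exponents in the same cluster is defective at $y$.
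\end{definition}

As $y\to b$, lengths within a cluster tend to zero, while lengths between clusters stay away from zero. So \emph{$G$ is compatible at $b$ if and only if $h$ is bounded near $b$.}

\begin{theorem}\label{purity}
Let $Z\subset B$ be a countable union of locally closed analytic subsets of codimension at least two. If $G$ is compatible at every point of $B\setminus Z$, then it is compatible at every point of $B$.
\end{theorem}
\begin{proof}
Let $b\in B$ and $d=\dim B$. We may assume $d\geq2$. Choose a finite branched covering $\pi$ from a neighborhood of $b$ onto a neighborhood of $0\in\C^d$, with $\pi^{-1}(0)=\{b\}$. Let $\Sigma'$ be a hypersurface containing $\pi(\Sigma)$ and the branch locus. By Lemma \ref{psh},
\[
h'(x):=\max_{y\in\pi^{-1}(x)}h(y)
\]
is continuous and plurisubharmonic outside $\Sigma'$.

Choose coordinates $(w,t)\in\C^{d-1}\times\C$ such that $\Sigma'$ does not contain the $t$-axis. There are $\varepsilon,\eta>0$ such that $\Sigma'$ misses the compact set $\{|w|\leq\varepsilon,\ |t|=\eta\}$. Let $h_0$ be the maximum of $h'$ on this set.

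The image of $\pi(Z)$ in the $w$-space has measure zero. Take $w$ outside this image with $|w|<\varepsilon$. The disc $\{w\}\times\{|t|\leq\eta\}$ meets $\Sigma'$ in finitely many points, and by hypothesis $h'$ is bounded near each of them. A bounded subharmonic function on a disc with finitely many punctures obeys the maximum principle. Hence $h'\leq h_0$ on this punctured disc.

Such $w$ are dense, so by continuity $h'\leq h_0$ on $\{|w|<\varepsilon,\ |t|<\eta\}\setminus\Sigma'$. By continuity again, $h\leq h_0$ on $U$ near $b$.
\end{proof}

\begin{remark}
If all exponents coincide at $b$, compatibility at $b$ says that every Stokes factor near $b$ preserves $\bigoplus_cG_c$. The subgroup $f_{y,\theta}(\bigoplus_cG_c)$ is then independent of $\theta$. Thus lattices in the graded pieces which are compatible in codimension one define an integral structure on the Stokes data. The graded pieces may have any rank.
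\end{remark}

\section{Quantum connections}
\subsection{Asymptotic classes}\label{asym}
Let $X$ be a Fano manifold. By the cone theorem, $B_X$ is a normal affine toric variety. Choose a basis $p_a$ of $H^2(X;\Z)$ and write $\tau=\sum\tau_ap_a$. The connection
\[
\nabla=d+\frac1z\sum_a(p_a*_\tau)\,d\tau_a-\Big(\frac1z\,(c_1(X)*_\tau)-\mu\Big)\frac{dz}{z}
\]
is flat. The standard fundamental solution gives an isomorphism $\Phi$ from $H^\bullet(X)$ to the space of multivalued flat sections. The Poincar\'e pairing of a flat section at $e^{-\pi\ii}z$ with one at $z$ is constant, and defines $[\cdot,\cdot)_X$. We use two facts from \cite{iri09}.
\begin{enumerate}
\item[(F1)] The monodromy along $\tau\mapsto\tau+2\pi\ii c_1(\ell)$ is $\Ch(\ell)^{\pm1}\cup$, the sign depending on conventions. It is a unipotent isometry.
\item[(F2)] $[\Gam\Ch E,\Gam\Ch F)_X=\chi(E,F)$ for $E,F\in K^0(X)$.
\end{enumerate}

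Assume that $X$ has simple spectrum. Let $U$ be the part of the open orbit of $B_X$ where the eigenvalues $u_i$ are distinct, and put $\Sigma=B_X\setminus U$. The following is the standard theory of semisimple isomonodromic deformations; see \cite{dub99} and \cite[\S2]{ggi}.
\begin{enumerate}
\item[(F3)] The flat sections form a family of Stokes filtered local systems on $U$ with exponents $-u_i$. Each graded piece has a generator, canonical up to sign, given by the normalized idempotent.
\item[(F4)] For generic $\theta$, the asymptotic classes $A_i$ are the images of these generators under $\Phi^{-1}f_{\tau,\theta}$. Ordered by $\Im(e^{-\ii\theta}u_i)$, they have a unitriangular Gram matrix, which is the Stokes matrix $f_{\tau,\theta-\pi}^{-1}f_{\tau,\theta}$. Stokes factors in opposite directions are inverse transposes of each other.
\item[(F5)] Along a path in $U\times S^1$ the basis $(A_i)$ changes, up to signs, by the mutations associated with the braid traced out by the points $e^{-\ii\theta}u_i$.
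\end{enumerate}
Here a mutation replaces adjacent vectors $(e,e')$ with $[e',e)=0$ by $(e',\,e-[e,e')e')$, or does the inverse. If the Gram matrix has entries in a ring $R$, this remains so after mutation, and the $R$-span of the basis is unchanged.

\subsection{Local blocks}
Let $b\in B_X$. Fix $\theta$ such that no difference of distinct eigenvalues at $b$ lies in $e^{\ii\theta}\R$. For $\tau\in U$ near $b$, each cluster is then an interval in the ordering of (F4). When necessary we perturb $\theta$ slightly to make it generic at $\tau$.

\begin{definition}\label{block}
For a cluster at $b$, let $W\subset H^\bullet(X)$ be the span of the asymptotic classes belonging to it. Their Gram matrix is called a local block at $b$.
\end{definition}

As $\tau$ moves near $b$, only mutations inside clusters occur. So $W$ is locally constant in $\tau$. Since $B_X$ is normal, $b$ has arbitrarily small neighborhoods whose intersection with $U$ is connected. Hence, whether a local block has entries in $R$ can be tested at one $\tau$ and on any mutation of the basis of $W$.

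\begin{proof}[Proof of Theorem \ref{main1}]
Let $G$ be the $R$-span of the generators in (F3). Suppose that the local blocks at $b$ have entries in $R$. We claim that $G$ is compatible at $b$.

The Stokes matrix is the ordered product of the factors $K_{\tau,\varphi}$ with $\theta-\pi<\varphi<\theta$. These are all unitriangular for the same ordering. As a cluster is an interval, its local block is the product of the corresponding diagonal blocks of the factors. Each off-diagonal position is used by at most one factor. By induction on the distance from the diagonal, the Stokes coefficients inside the cluster are integral polynomials in the entries of the local block. The opposite directions are covered by the last sentence of (F4). This proves the claim.

By hypothesis, $G$ is thus compatible at a very general point of each divisorial component of $\Sigma$. It is trivially compatible on $U$. By Theorem \ref{purity}, it is compatible at the torus fixed point. There $c_1(X)*$ is the nilpotent operator $c_1(X)\cup$, so there is just one cluster. Hence the Stokes matrices near the fixed point have entries in $R$. By (F5) the same holds on all of $U$.
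\end{proof}

\section{Local blocks along divisors}
\subsection{Vanishing paths}\label{paths}
Let $b$ be a point where $B_X$ and $\Sigma$ are smooth and $\Sigma$ has a local equation $t=0$. Fix a cluster at $b$, with span $W$. Let $\kappa$ be the isometry of $W$ defined by $[v,v')=[\kappa v',v)$.

We recall the usual description of mutations by paths (\cite[\S2.6]{ggi}). Enclose the cluster in a small disc with a base point on its boundary. A simple path from an eigenvalue to the base point, avoiding the other eigenvalues, determines a vector of $W$ up to sign. A system of such paths, one from each eigenvalue and disjoint except at the base point, gives a mutation of the basis of asymptotic classes. Two rules will be used.
\begin{enumerate}
\item[(P1)] Rotating the interior of the disc through $2\pi$ transforms the vector of every path by $\pm\kappa^{\epsilon}$. Here $\epsilon\in\{\pm1\}$ is fixed by the orientation conventions. This is the action of the full twist; apply \cite[Proposition 2.16]{ss} twice.
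\item[(P2)] Let $t$ go once around $0$, and drag a path along with the eigenvalues. By (F5), its vector is transformed by $\pm M$, where $M$ is the monodromy or its inverse. By (F1), $M$ is a unipotent isometry, and $M=1$ if $b$ lies in the open orbit.
\end{enumerate}

Suppose that the eigenvalues in a disc are close to the vertices of a regular $m$-gon. Number the vertices by $j\in\Z$, lifting their arguments to $\R$. Let $\gamma_j$ run radially outward from the $j$-th vertex, and then along the boundary to a fixed lift of the base point. Write $\pm e_j$ for its vector. Any $m$ consecutive $e_j$ have a unitriangular Gram matrix, in one of the two orders. A rotation through $2\pi/m$ drags $\gamma_j$ to $\gamma_{j+1}$.

\subsection{Two types of collisions}
The next two lemmas recover the Stokes matrices of $\PP^{m-1}$ \cite{guz} and of the $A_m$ singularity from the monodromy alone. The orthogonality in Lemma \ref{interior} is related to the vanishing theorem of \cite{cdg}.

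\begin{lemma}\label{boundary}
Suppose that, on a disc transverse to $\Sigma$ at $b$, a cluster consists of the $m$ values of a Puiseux series $u_0+\beta t^{1/m}+\cdots$ with $\beta\neq0$. Then its local block is integral.
\end{lemma}
\begin{proof}
As $t$ goes around $0$, the polygon rotates through $2\pi/m$. By (P2) we may take $e_j=M^je_0$. In particular $M$ preserves $W$. Since $M$ is unipotent and $\dim W=m$, the function $P(k):=[e_0,M^ke_0)$ is a polynomial of degree less than $m$. We have $P(0)=1$, and $P$ vanishes either at $-1,\dots,-(m-1)$ or at $1,\dots,m-1$. Hence
\[
P(k)=\binom{m-1\pm k}{m-1}.
\]
So $[e_i,e_j)=P(j-i)$ is an integer.
\end{proof}

\begin{lemma}\label{interior}
Let $b$ lie in the open orbit. Suppose that, on a disc transverse to $\Sigma$ at $b$, a cluster consists of the values of finitely many series in $t^{1/m_a}$,
\[
u_0+\alpha_at+\beta_at^{(m_a+1)/m_a}+\cdots .
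\]
Assume that the $\alpha_a$ are distinct, and that $\beta_a\neq0$ whenever $m_a\geq2$. Then the local block is integral.
\end{lemma}
\begin{proof}
For small $t$, the values of the different series lie in disjoint small discs. Join these discs to the base point by disjoint paths. Inside the $a$-th disc take the paths of \S\ref{paths}, with vectors $e^a_j$. Their spans $W_a$ form a semiorthogonal decomposition of $W$.

As $t$ goes around $0$, the whole configuration rotates through $2\pi$, and the $a$-th polygon rotates through a further $2\pi/m_a$. Since $M=1$, the rules (P1) and (P2) give
\begin{equation}\label{shift}
\kappa^\epsilon e^a_{j+1}=\pm e^a_j .
\end{equation}
Thus $\kappa$ preserves each $W_a$. The identity $[v,v')=[\kappa v',v)$ now shows that the $W_a$ are mutually orthogonal on both sides. It also shows that $\kappa|_{W_a}$ is the operator $\kappa$ of $W_a$.

Fix $a$ with $m=m_a\geq2$, drop it from the notation, and put $L=\kappa^{-\epsilon}$. By \eqref{shift} we may take $e_j=L^je_0$. Applying (P1) in the small disc gives $e_m=\pm L^{-1}e_0$, so $L^{m+1}e_0=\pm e_0$. The function $P(k):=[e_0,L^ke_0)$ therefore satisfies
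\[
P(k+m+1)=\pm P(k),\qquad P(k)=[\kappa L^ke_0,e_0)=P(\epsilon-k).
\]
In particular $P(0)=P(\epsilon)=1$. By unitriangularity, $P$ vanishes at the $m-1$ integers nearest to $0$ on one side of $0$. Since $P(\epsilon)\neq0$, these are $-\epsilon,\dots,-(m-1)\epsilon$. Together with $0$ and $\epsilon$ they represent every class modulo $m+1$. Hence $P$ takes values in $\{0,\pm1\}$.
\end{proof}

For clusters of size two, no assumption on the expansion is needed.

\begin{corollary}
Let $X$ be a Fano manifold with simple spectrum. Suppose that at a general point of every divisor of $B_X$ all eigenvalues have multiplicity at most two. Then the entries of the Stokes matrices of $X$ are real cyclotomic integers.
\end{corollary}
\begin{proof}
For a cluster $\{u_1,u_2\}$, the function $(u_1-u_2)^2$ is $t^k$ times a unit, with $k\geq1$. Going twice around $t=0$ rotates the pair through $2\pi k$. By (P1) and (P2), $\kappa^{\epsilon k}M^{-2}$ acts by signs on a basis of $W$. The isometry $M$ commutes with $\kappa$, so $\kappa^{2\epsilon k}=M^4$ is unipotent.

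If $s$ is the off-diagonal entry of the block, then $\det\kappa=1$ and $\operatorname{tr}\kappa=2-s^2$. Hence $s=\zeta+\zeta^{-1}$ for a root of unity $\zeta$. Apply Theorem \ref{main1}.
\end{proof}

\subsection{Normal spectral covers}
Let $X$ be as in Theorem \ref{main2}, and put $\mathcal S=\operatorname{Spec}QH(X)$. This is a normal scheme, finite and flat over $B_X$, and hence generically \'etale. We regard $u:=c_1(X)$ and the $p_a$ as functions on $\mathcal S$. By induction on the degree, the $p_a$ generate $QH(X)$ as a $\Lambda$-algebra.

\begin{lemma}\label{du}
We have $du=\sum_ap_a\,d\tau_a$ on the \'etale locus of $\mathcal S$ over the open orbit. In particular $X$ has simple spectrum.
\end{lemma}
\begin{proof}
Flatness of $\nabla$ gives $\partial_{\tau_a}(c_1(X)*)=p_a*+[p_a*,\mu]$. Multiply by the projector onto one sheet, which commutes with $p_a*$, and take the trace. This gives $\partial_{\tau_a}u=p_a$ on that sheet. If $u$ agreed identically on two local sheets, so would all the $p_a$, and the sheets would coincide.
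\end{proof}

\begin{proposition}\label{normal}
The local blocks at a very general point $b$ of a divisorial component $D$ of $\Sigma$ are integral.
\end{proposition}
\begin{proof}
Take coordinates $(t,w)$ at $b$ with $\Sigma=\{t=0\}$. The covering $\mathcal S$ is normal and \'etale outside $\Sigma$. Over a neighborhood of $b$ it is therefore a disjoint union of branches $x^m=t$. On a branch write
\[
u=u_0(w)+u_1(w)x+u_2(w)x^2+\cdots .
\]
Since $b$ is very general, we may assume that $u_1$ vanishes at $b$ only if it vanishes identically. We may assume the same for the difference of the functions $u_0$ of any two branches.

\emph{The case where $D$ meets the open orbit.} By Lemma \ref{du},
\[
du=p\,dt+\sum_jp'_j\,dw_j,
\]
where $p$ and the $p'_j$ are holomorphic and generate $\mathcal O_{\mathcal S}$ over $\mathcal O_{B_X}$ near $b$. So they separate the points over $b$, and they generate the fibre algebra $\C[x]/(x^m)$ of each branch.

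From $\partial_xu=mx^{m-1}p$ we get $u=u_0(w)+O(x^m)$. If $m\geq2$, then $p'_j=\partial_{w_j}u$ has no term linear in $x$. Hence $p$ has a nonzero linear term at $b$. Integrating, we find
\[
u=u_0+\alpha t+\beta t^{(m+1)/m}+\cdots
\]
on the transverse disc through $b$. Here $\alpha$ is the value of $p$ over $b$, and $\beta\neq0$ if $m\geq2$.

Two branches in the same cluster have the same function $u_0(w)$, and so the same values of the $p'_j$ over $b$. Their values of $\alpha$ must then differ. Thus Lemma \ref{interior} applies.

\emph{The case where $D$ is a toric divisor.} The forms $d\tau_a$ are a frame of logarithmic forms near $b$. So
\[
du=p\,\frac{dt}{t}+\sum_jp'_j\,dw_j,
\]
with $p$ and $p'_j$ generating as before. Now $mp=x\partial_xu$, so $p$ vanishes on $x=0$. Two branches in the same cluster would have the same values of $p$ and of all $p'_j$ over $b$. Hence each cluster is a single branch.

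If $m=1$, the block is $(1)$. Let $m\geq2$. If $u_1$ vanished identically, neither $p$ nor any $p'_j$ would have a term linear in $x$, which is impossible. So $u_1\neq0$ at $b$, and Lemma \ref{boundary} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(1) By Lemma \ref{du}, Proposition \ref{normal} and Theorem \ref{main1}, the Stokes matrices are integral. By (F5), the span $V_\Z$ is unchanged along every path in $U\times S^1$. The group $\pi_1(U)$ surjects onto the fundamental group of the open orbit. So (F1) shows that $V_\Z$ is stable under $\Ch(\ell)\cup$.

(2) We first explain the role of Gamma conjecture I. It implies that at $\tau=0$ there is a simple eigenvalue of strictly largest real part, and that $\Phi(\Gam)$ spans the flat sections of smallest growth as $z\to+0$. By \cite[Theorem 1.1]{hklsu}, this persists for all $\tau$ near $0$, and hence at a point of $U$. There, for generic $\theta$ near $0$, the asymptotic class of that eigenvalue spans the same line.

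Now let $\Gam$ be proportional to $A_i$. Both have self-pairing $1$, because $\chi(\mathcal O_X,\mathcal O_X)=1$. Hence $\Gam=\pm A_i\in V_\Z$. By (1), $V_\Z$ contains $\Gam\Ch(\ell)$ for every line bundle $\ell$. These classes span $\Gam\Ch K^0(X)\otimes\mathbb Q$, since $H^2(X)$ generates the cohomology. Comparing dimensions gives the first equality.

If line bundles generate $K^0(X)$ modulo torsion, then $\Gam\Ch K^0(X)$ has finite index in $V_\Z$. The pairing is unimodular on both lattices: on the former by (F2) and Poincar\'e duality in $K$-theory, and on the latter by (F4). So the index is one.
\end{proof}

\subsection{Frobenius manifolds}
The spectral cover of a Frobenius manifold is the analytic spectrum of its tangent sheaf. When it is smooth, the multiplication comes from the unfolding of an isolated hypersurface singularity \cite{her}. For integrality, normality is enough.

\begin{theorem}\label{frob}
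Let $F$ be a complex Frobenius manifold with Euler field $E$ and normal spectral cover. If $E\circ$ has only one eigenvalue at $b\in F$, then the Stokes matrices at the points near $b$ where $E\circ$ has distinct eigenvalues are integral.
\end{theorem}
\begin{proof}
The spectral cover is reduced, so $F$ is generically semisimple. Facts (F3)--(F5) hold for its first structure connection \cite{dub99}. This connection is holomorphic on $F\times\C^*$, so $M=1$ in (P2). The eigenvalues of $E\circ$ are canonical coordinates. Hence the coefficients of $du$ are the coordinate vector fields, viewed as functions on the spectral cover, and these generate its structure sheaf. The first case in the proof of Proposition \ref{normal} thus applies along every divisor. We conclude as in the proof of Theorem \ref{main1}, with $b$ in place of the fixed point.
\end{proof}

\begin{remark}
Normality cannot be omitted. The Frobenius manifold of the dihedral group $I_2(m)$ has spectral cover $\{p^2=t^{m-2}\}\times\C$ and Stokes coefficient $\pm2\cos(\pi/m)$. For $m\geq4$ the cover is not normal and the coefficient is not an integer.
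\end{remark}

\section{Examples}\label{ex}
For $1\leq k\leq n-1$, let
\[
X=X_{n,k}:=\{(p,H_1,\dots,H_k)\in\PP^n\times(\PP^{n\vee})^k\mid p\in H_1\cap\dots\cap H_k\}.
\]
This is a fibre product of $k$ projective bundles over $\PP^n$. So its cohomology is generated by the hyperplane classes $x_0,\dots,x_k$, and $K^0(X)$ is generated by line bundles. We have
\[
c_1(X)=(n+1-k)x_0+n(x_1+\dots+x_k).
\]
The basis dual to the $x_i$ is represented by lines. Hence $X$ is Fano and $\Lambda=\C[q_0,\dots,q_k]$. The case $k=1$ is a Milnor hypersurface, which is treated in \cite{hklso}.

\begin{lemma}\label{ring}
There is an isomorphism
\[
QH(X)\cong\C[x_0,\dots,x_k,q_0]\Big/\Big(x_0^{n+1}-q_0\prod_{i=1}^k(x_0+x_i)\Big).
\]
In particular $QH(X)$ is normal.
\end{lemma}
\begin{proof}
All $q_i$ have degree at least two. So by Givental's mirror theorem \cite{giv}, the $J$-function of $X$ is
\[
q^{x/z}\sum_{d\geq0}q^d\,
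\frac{\prod_{i=1}^k\prod_{m=1}^{d_0+d_i}(x_0+x_i+mz)}{\prod_{i=0}^k\prod_{m=1}^{d_i}(x_i+mz)^{n+1}}.
\]
It is annihilated by $D_0^{n+1}-q_0\prod_i(D_0+D_i+z)$, where $D_i=zq_i\partial_{q_i}$. The symbol of this operator gives the stated relation. We thus have a homomorphism from the right hand side to $QH(X)$.

For $i\geq1$, the relation $\sum_{a=0}^n(-x_0)^ax_i^{n-a}=0$ holds in $H^\bullet(X)$. Modulo $q_0$, the operator $x_0*$ is the cup product, and $x_i^{*a}=x_i^a$ for $a<n$ by degree. Counting lines in the fibre $\PP^{n-1}$ gives $x_i^{*n}\equiv x_i^n+q_i$. So the same polynomial, evaluated in $QH(X)$, equals $q_i$ modulo $q_0$. By induction on the degree, the homomorphism is surjective. Its source is a domain of dimension $k+1=\dim QH(X)$, so it is an isomorphism.

Finally, the hypersurface $x^{n+1}=y_0y_1\cdots y_k$ is smooth in codimension one, and hence normal.
\end{proof}

\begin{lemma}\label{gam}
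For real $\tau\in U$ and generic $\theta$ near $0$, the class $\Gam$ is proportional to an asymptotic class.
\end{lemma}
\begin{proof}
Consider the Laurent polynomial
\[
g=\sum_{j=1}^{n-k}y_{0j}+\frac{q_0\prod_{i=1}^k(1+a_i^{-1})}{\prod_jy_{0j}}
+\sum_{i=1}^k\Big(\sum_{j=1}^{n-1}y_{ij}+\frac{q_i(1+a_i)}{\prod_jy_{ij}}\Big)
\]
in $\dim X$ variables. By Iritani's formula for toric complete intersections \cite{iri11}, for $q_i,z>0$ the function $\int_X\Phi(\Gam)$ equals
\[
\int_{a,y>0}e^{-g/z}\,d\log a\;d\log y
\]
up to a nonzero constant and a power of $z$. (At $z=1$, the Mellin transform of this integral in $q$ is $\prod_{i=0}^k\Gamma(s_i)^{n+1}/\prod_{i=1}^k\Gamma(s_0+s_i)$.) Since $H^2(X)$ generates the cohomology, the other components of $\Phi(\Gam)$ are obtained by applying polynomials in the $D_i$, $q_i$ and $z$. They are thus sums of integrals of the same kind with Laurent polynomial amplitudes.

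In logarithmic coordinates, $g$ is proper and has positive definite Hessian. Its only critical point is therefore its minimum, say with value $T$. Each of the integrals can be written as $\int_T^\infty e^{-v/z}\nu(v)\,dv$, where $\nu$ is a period of the fibres of $g$. It is real analytic on $(T,\infty)$ and has regular singularities. So the ray of integration may be turned through a small angle in either direction.

It follows that $e^{T/z}\Phi(\Gam)$ has moderate growth on $|\arg z|<\pi/2+\varepsilon$ for some $\varepsilon>0$. For generic $\theta$ with $|\theta|<\varepsilon$, expand $\Gam$ in asymptotic classes. An eigenvalue $u_i\neq T$ with nonzero coefficient would violate this bound somewhere on $[\theta-\pi/2,\theta+\pi/2]$. Hence only the class with eigenvalue $T$ occurs.
\end{proof}

Real points are Zariski dense in $H^2(X)$, so $U$ contains one. Combining Lemmas \ref{ring} and \ref{gam} with Theorem \ref{main2}, we obtain the following.

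\begin{corollary}
For $1\leq k\leq n-1$, the asymptotic classes of $X_{n,k}$ are $\Gam\Ch(E_i)$ for a basis $E_1,\dots,E_N$ of $K^0(X_{n,k})$, and the Stokes matrix is $(\chi(E_i,E_j))_{i,j}$.
\end{corollary}

\end{document}
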